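\documentclass[oneside,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\sys}{sys}

\title{Length Spectra and Gap Statistics for Random Translation Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the length spectrum of a Masur--Veech random translation surface of genus $g$ and area $8\pi(g-1)$ converges, as $g\to\infty$, to the Poisson point process with intensity $(\cosh t-1)\,dt/t$. This is exactly the process found by Mirzakhani and Petri for random hyperbolic surfaces. After normalizing the area, the same limit holds in all strata with zeros of bounded order. We also prove a Poisson limit for the holonomy vectors of short saddle connections in arbitrary strata, including the minimal one. It follows that the gaps between saddle connection directions are asymptotically independent and exponential in every non-hyperelliptic component. These results answer two questions of Masur, Rafi, and Randecker. The main tool is a large genus formula for volumes of moduli spaces of translation surfaces with prescribed polygonal boundary.
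\end{abstract}

\maketitle

\section{Introduction}

\subsection{Translation surfaces and closed geodesics}
A nonzero holomorphic one-form turns a closed Riemann surface $X$ into a \emph{translation surface}: a flat surface with cone angle $2\pi(m+1)$ at each zero of order $m$. Straight segments between zeros that meet no other zero are \emph{saddle connections}, and their periods are their \emph{holonomy vectors}. A closed geodesic is either a chain of saddle connections or a core curve of a flat cylinder. The \emph{length spectrum} of $X$ is the counting measure
\[
\mathcal L(X):=\sum_\gamma\delta_{\ell(\gamma)},
\]
where $\gamma$ runs over the primitive unoriented free homotopy classes of closed curves and $\ell(\gamma)$ is the length of a geodesic in the class.

The surfaces of genus $g$ with zeros of orders $\kappa=(m_1,\ldots,m_n)$ form a stratum $\mathcal H(\kappa)$. A \emph{random} surface of given area is one sampled from the Masur--Veech measure. We put
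\[
P:=\sum_i(m_i+1)=2g-2+n,\qquad Q:=\sum_i m_i(m_i+1).
\]

Mirzakhani and Petri~\cite{MP} showed that the length spectrum of a Weil--Petersson random hyperbolic surface converges in large genus to the Poisson process with intensity $(\cosh t-1)\,dt/t$. Looking for a flat counterpart, Masur, Rafi, and Randecker~\cite{MRR} proved a Poisson law for saddle connections of length about $1/g$ on unit-area surfaces in the principal stratum $\mathcal H(1^{2g-2})$ and in two related families of strata. Their proof collapses saddle connections, which cannot be done to a closed curve. They asked whether closed geodesics, which appear at the scale $1/\sqrt g$, also obey a Poisson law. They also asked whether their theorem holds in the minimal stratum $\mathcal H(2g-2)$, where every saddle connection is closed. We answer both questions.

\subsection{The length spectrum}
Our main result is that the flat and hyperbolic length spectra have the same limit.

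\begin{theorem}\label{thm:spectrum}
Fix $M$. Let $\mathcal C_g$ be a stratum of genus $g$, or a connected component of one, whose zeros have order at most $M$. Let $X_g$ be a random surface of area $2\pi Q$ in $\mathcal C_g$. As $g\to\infty$, the length spectrum $\mathcal L(X_g)$ converges in distribution to the Poisson point process on $[0,\infty)$ with intensity
\[
\frac{\cosh t-1}{t}\,dt .
\]
\end{theorem}

In the principal stratum $2\pi Q=8\pi(g-1)$. Thus the systole of a random unit-area translation surface satisfies
\[
\mathbb P\bigl(\sqrt{8\pi g}\,\sys(X)>t\bigr)\longrightarrow
\exp\Bigl(-\int_0^t\frac{\cosh s-1}{s}\,ds\Bigr).
\]
The proof gives a geometric meaning to each term of the series $(\cosh t-1)/t=\sum_{k\ge1}t^{2k-1}/(2k)!$. The $k$th term is the intensity of the geodesics made of $k$ saddle connections, where cylinders are counted with $k=1$. These families are asymptotically independent; see Proposition~\ref{prop:cores}.

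\subsection{Gap distributions}
For saddle connections we need no restriction on the zeros. Let $\Lambda^+(X)$ be the counting measure of the holonomy vectors of unoriented saddle connections, regarded as points of the half-plane $\mathbb R^2/\pm1$.

\begin{theorem}\label{thm:holonomy}
Let $\mathcal C_g$ be any stratum of genus $g$, or any non-hyperelliptic component of one, and let $X_g$ be a random unit-area surface in $\mathcal C_g$. As $g\to\infty$, the dilated process $P\Lambda^+(X_g)$ converges in distribution to the Poisson point process of intensity $1$ on $\mathbb R^2/\pm1$.
\end{theorem}

In the minimal stratum this gives $\mathbb P(2g\sys(X)>t)\to e^{-\pi t^2/2}$. Hence some restriction on the orders is necessary in Theorem~\ref{thm:spectrum}. We do not determine the sharp one.

Let $\Delta_i$ be the successive angular gaps between the directions of saddle connections of length at most $R$. Extending work of Athreya and Chaika~\cite{AC}, Fu and Sanchez~\cite[Theorem~2]{FS} showed that, for almost every unit-area surface in a component $\mathcal C$, the proportion of indices $i$ with $R^2\Delta_{i+j_\ell}\le t_\ell$ for $1\le\ell\le m$ has a limit $G_{\mathcal C;\,j_1,\ldots,j_m}(t_1,\ldots,t_m)$ as $R\to\infty$. They found its large genus behavior for the strata treated in~\cite{MRR}. That behavior is universal.

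\begin{corollary}\label{cor:gaps}
For any sequence of non-hyperelliptic components $\mathcal C_g$ and any distinct $j_1,\ldots,j_m\in\mathbb Z$,
\[
\lim_{g\to\infty}\ \sup_{t_1,\ldots,t_m\ge0}
\Bigl|G_{\mathcal C_g;\,j_1,\ldots,j_m}(t_1,\ldots,t_m)-\prod_{\ell=1}^m\bigl(1-e^{-P^2t_\ell/2}\bigr)\Bigr|=0 .
\]
\end{corollary}

\subsection{Related literature}
Zhang~\cite{Zha} addresses the first question of~\cite{MRR} for closed saddle connections of length about $1/\sqrt g$. Such loops account for the term $k=1$ above. Bowen, Rafi, and Vallejos~\cite{BRV} announced a Benjamini--Schramm limit for the principal stratum. That limit describes the neighborhood of a typical point and sees no short closed geodesic. They point out that geodesics through several zeros are not accessible to Siegel--Veech theory. First moments for single saddle connections are known in all strata; see \cite{EMZ,Agg,CMSZ,Ran}. In fixed genus, the measure of surfaces with several short saddle connections was bounded by Masur and Smillie~\cite{MS} and by Dozier~\cite{Doz}. The intensity in Theorem~\ref{thm:spectrum} also occurs for random maps~\cite{JL,BGL}.

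The coordinates of Section~\ref{sec:strips} are a variant of Veech's zippered rectangles~\cite{Ve82}. Deformations that keep one foliation fixed were studied by Minsky and Weiss~\cite{MW}, and polytopes of edge weights on ribbon graphs appear in volume computations such as~\cite{Yak}. As in~\cite{MP,MRR}, we obtain Poisson limits from factorial moments. The passage from Theorem~\ref{thm:holonomy} to Corollary~\ref{cor:gaps} follows~\cite{FS}.

\subsection{Proof strategy}
We cut along the saddle connections to be counted and compute the volume of the space of possible complements. Theorem~\ref{thm:volume} says that this volume asymptotically depends only on the dimension. It plays the role of the estimates for Weil--Petersson volumes of bordered surfaces in~\cite{MP}.

The horizontal separatrices divide a surface with boundary into strips. Their lengths form a positive flow on a directed graph, and the real parts of the boundary vectors enter only as sources of this flow. The sources can be changed by adding flow along directed paths. This costs little area, because the heights of all the strips add up to less than the perimeter. If the graph is strongly connected, we can thus make the boundary vertical at a bounded cost. For vertical boundary, the volume reduces to Aggarwal's asymptotics. We then show that the graph has no small cuts. This gives strong connectivity, and it also makes the cost tend to zero.

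Finally, a geodesic of bounded length may contain arbitrarily many saddle connections. We control their number through locally shortest geodesics, whose complements always have strongly connected graphs.

\section{Preliminaries}

\subsection{Strata and their volumes}
At a zero of order $m$ there are $m+1$ rays in any given direction, called \emph{prongs}. We label the zeros and \emph{frame} each one by marking a rightward prong. This labels the prongs in every direction and does not affect probabilities.

The stratum has complex dimension $d=P+1$. On framed surfaces of all areas, let $Z_\kappa$ be Lebesgue measure in period coordinates multiplied by $e^{-\area}$. Its total mass $Z(\kappa)$ is the Masur--Veech volume times $\frac12\Gamma(d)\prod(m_i+1)$, where $\Gamma(d)=(d-1)!$. So Aggarwal's theorem~\cite[Theorem~1.4]{Agg} states that, uniformly in $\kappa$,
\begin{equation}\label{equ:Aggarwal}
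Z(\kappa)=\bigl(2+O(1/g)\bigr)\Gamma(d).
\end{equation}
This remains true with marked points, since marking a point multiplies both $Z(\kappa)$ and $\Gamma(d)$ by $d$.

We work with $\mathbb P:=Z_\kappa/Z(\kappa)$. Under $\mathbb P$ the area has the Gamma distribution with parameter $d$ and is independent of the surface rescaled to unit area. In particular $\area/d\to1$ in probability. For large $g$, each non-hyperelliptic component has probability at least $1/3$. This follows from the classification of components~\cite{KZ}, the asymptotic equality of the two spin volumes~\cite[Theorem~1.6]{CMSZ}, and the formulas of~\cite{AEZ}, by which hyperelliptic volumes are negligible.

\subsection{Surfaces with boundary}
A \emph{bordered surface} $Y$ is a compact connected surface with nonempty boundary, glued from Euclidean triangles by translations. The unglued sides are its \emph{edges}, the boundary vertices are its \emph{corners}, and the interior vertices are its \emph{zeros}. All are labeled, and the zeros are framed. Zeros have positive order, apart from marked points that we mention explicitly. Saddle connections in $Y$ join vertices and are not edges.

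The \emph{type} $\tau$ of $Y$ records the orders of the zeros and, in cyclic order on each boundary component, the edge vectors $v_e=x_e+iy_e$ and the corner angles $\theta_c$. Edges are oriented with $Y$ on their left, so $\sum v_e=0$. Let $\Sigma$ be the set of vertices. Surfaces of type $\tau$ have period coordinates in a translate of $H^1(Y,\partial Y\cup\Sigma;\mathbb C)$. Let $Z_\tau$ be Lebesgue measure multiplied by $e^{-\area}$, and let $Z(\tau)$ be its total mass. Lebesgue measure on an affine space is always normalized by the integer lattice. The \emph{mass} of a set of surfaces is its $Z_\tau$-measure. Rotating $\tau$ does not change $Z(\tau)$.

Suppose that $Y$ has genus $g$, has $b$ boundary components, and has $n$ zeros with $P$ prongs in total. By Gauss--Bonnet, the complex dimension is
\begin{equation}\label{equ:dim}
d=2g+b+n-1=1+P+\frac1{2\pi}\sum_c(\theta_c-\pi).
\end{equation}
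The \emph{excess} of a boundary component is the sum of $\theta_c-\pi$ over its corners. It lies in $2\pi\mathbb Z$. A component is \emph{flat} if all its angles equal $\pi$. The type of a flat cylinder of circumference $w$ has mass $\int_0^\infty we^{-wh}dh=1$.

Consider configurations of $j$ oriented saddle connections with disjoint interiors on a closed or bordered surface. The types $\tau_i$ of the complementary pieces $Y_i$ are determined by the holonomies $v\in\mathbb C^j$, the prongs at both ends, and the distribution of the zeros and boundary components among the pieces. The exact sequence
\[
0\to\bigoplus_iH^1(Y_i,\partial Y_i\cup\Sigma_i;\mathbb Z)\to H^1(Y,\partial Y\cup\Sigma;\mathbb Z)\to\mathbb Z^j\to\bigoplus_iH^2(Y_i,\partial Y_i;\mathbb Z)
\]
gives the \emph{cutting formula}
\begin{equation}\label{equ:cutting}
\int\#\{\text{configurations}\}\,dZ_\tau=\sum\int\prod_iZ(\tau_i)\,dv .
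\end{equation}
The sum is over the discrete choices, and $v$ ranges over the affine space on which the edge vectors of each piece sum to zero. This is an identity of measures, so we may impose conditions on $v$ and on the pieces. If there is only one piece, then $v$ is unconstrained and the dimension drops by $j$.

Call $\tau$ \emph{generic} if no nonzero sum of distinct edge vectors is horizontal. Almost every rotation of a type is generic. For a generic type, let $q_c$ be the number of horizontal rays entering the surface at $c$, and call $c$ a \emph{peak} if $q_c=0$. A corner of angle at least $\pi$ is never a peak. The excess of a component equals $\pi\sum(q_c-1)$. Hence all excesses are nonnegative when there is at most one peak. In that case \eqref{equ:dim} gives
\begin{equation}\label{equ:convex}
d\ge P+1,\qquad\text{and $d=1$ only for an annulus whose two excesses vanish.}
\end{equation}

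\subsection{Distributing the zeros}
Take $n$ zeros with $P$ prongs in total. Each has at least two prongs, and $\binom ni^2\le\binom{2n}{2i}$. So at most $(P+1)\binom Pp^{1/2}$ subsets have exactly $p$ prongs; by taking complements it suffices to check this for $p\le P/2$. By iteration, the number of ordered partitions into sets with $P_1,\ldots,P_r$ prongs is at most
\begin{equation}\label{equ:multinomial}
(P+1)^r\binom{P}{P_1,\ldots,P_r}^{1/2}.
\end{equation}
Suppose $P\le d$, and let $N_u$ be the number of subsets with at most $u-1$ prongs. For $u\le d/2$, the same inequality gives $N_u\le u\binom d{u-1}^{1/2}$. Also $\Gamma(u)\Gamma(d-u)\le\frac4{d-1}\binom d{u-1}^{-1}\Gamma(d)$. Therefore
\begin{equation}\label{equ:sum}
\sum_{2\le u\le d/2}N_u\,\Gamma(u)\Gamma(d-u)=O\bigl(d^{-3/2}\,\Gamma(d)\bigr).
\end{equation}

\subsection{Point processes}
High moments of saddle connection counts can be infinite, so we use a restricted method of moments.

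\begin{lemma}\label{lem:Poisson}
Let $\Xi_g$ be random finite sets whose elements carry marks in a compact metric space with a finite measure $\lambda$. Suppose that some subsets of $\Xi_g$, including $\varnothing$, are called good, and that subsets of good sets are good. Assume that for every $r\ge0$:
\begin{enumerate}
\item[(a)] the mean measure of the marks of ordered good $r$-sets converges setwise to $\lambda^{\otimes r}$;
\item[(b)] the expected number of good $r$-sets contained in an $(r+1)$-set that is not good tends to $0$.
\end{enumerate}
Then the marks converge in distribution to the Poisson process with intensity $\lambda$.
\end{lemma}

\begin{proof}
Let $E_K$ be the event that all subsets of size at most $K$ are good. Outside $E_K$, every good $r$-set lies in a set of size at most $r+K$ that is counted in (b). Hence $\mathbb P(E_K)\to1$, and the complement of $E_K$ contributes $o(1)$ to (a). This remains true if $K\to\infty$ slowly enough. Replace $\Xi_g$ by $\varnothing$ outside $E_K$. All factorial moments then converge to those of the Poisson process, and \cite[Theorem~1.23]{Bol} applies.
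\end{proof}

Write $g_t=\operatorname{diag}(e^{t/2},e^{-t/2})$.

\begin{lemma}\label{lem:components}
Suppose that a point process depends $g_t$-equivariantly on the surface and converges under $\mathbb P$ to a Poisson process $\Pi$. Suppose that the intensity of $\Pi$ satisfies $\lambda(g_tA\cap A)\to0$ as $t\to\infty$ for compact $A$. Then the process also converges to $\Pi$ on non-hyperelliptic components.
\end{lemma}

\begin{proof}
The conditional laws are at most three times the unconditional ones. So they are tight, and each limit is $g_t$-invariant and absolutely continuous with respect to the law of $\Pi$. The condition on $\lambda$ makes $\Pi$ mixing, hence ergodic. Each limit therefore equals the law of $\Pi$.
\end{proof}

\section{Strip diagrams}\label{sec:strips}

\subsection{Coordinates}
Let $\tau$ have a non-horizontal edge. A \emph{separatrix} is a horizontal ray from a vertex into the interior. Call $Y$ \emph{regular} if it has no horizontal saddle connection. By \eqref{equ:cutting}, a nonseparating saddle connection is almost never horizontal, and the holonomy of a separating one is, up to sign, a sum of edge vectors. So almost every surface of a generic type is regular.

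On a regular surface every separatrix ends on a non-horizontal edge. Otherwise its closure would be a minimal component of the horizontal foliation, bounded by saddle connections. The separatrices therefore cut $Y$ into trapezoids or triangles, called \emph{strips}. The \emph{diagram} $G$ of $Y$ is the connected directed graph with one node for each strip and one \emph{arrow} $a$ for each separatrix. The arrow points from the strip $a^-$ below it to the strip $a^+$ above it. We regard the gluing pattern as part of $G$.

Given $G$, the surface is determined by the heights $h_s>0$ of the strips and the lengths $\ell_a>0$ of the separatrices. The constraints are
\begin{equation}\label{equ:constraints}
\sum_{s\text{ along }e}h_s=|y_e|\quad(e\text{ non-horizontal}),\qquad
(\partial\ell)_s:=\sum_{a^-=s}\ell_a-\sum_{a^+=s}\ell_a=\beta_s .
\end{equation}
Here $\beta_s$ is the integral of $dx$ over the part of $\partial Y$ that borders $s$. It depends only on $\tau$, $G$ and $h$. We have $\sum\beta_s=0$ and $\|\beta\|\le\|x\|$, where $\|\cdot\|$ denotes the $\ell^1$ norm. Also $\sum h_s=\|y\|/2$. Put $w_a:=(h_{a^-}+h_{a^+})/2$. The area is $\sum w_a\ell_a$ plus a contribution from the horizontal edges, which is at most $\|x\|\|y\|/4$.

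In these coordinates Lebesgue measure is $dh\,d\ell$. Indeed, the imaginary parts of the periods and the $h_s$ are integer combinations of each other. For fixed $h$, the same holds for the real parts and the $\ell_a$, up to additive constants.

We will also cut along separatrices. Their lengths, and the heights at which they meet the boundary, are integer linear functions of $\ell$ and $h$. Once these are fixed, the remaining coordinates are those of the pieces. Let $\tau$ have perimeter at most $L$. Prescribe $j$ separatrices and the combinatorics of the pieces that they cut out. By Fubini's theorem, the corresponding surfaces on which these separatrices have length at most $T$ have mass at most
\begin{equation}\label{equ:sepcut}
(1+T)^j(1+L)^j\sup\prod_iZ(\tau_i),
\end{equation}
where the supremum is over the lengths and heights. Conditions on the pieces may again be imposed.

\subsection{Changing the boundary}
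Fix $G$ and $h$, and set
\[
K(\beta):=\int_{\ell>0,\ \partial\ell=\beta}e^{-\sum w_a\ell_a}\,d\ell .
\]
Suppose that $G$ is strongly connected. The \emph{distance} from one strip to another is the least value of $\sum w_a$ over directed paths. Let $\rho$ be the diameter. A shortest path visits each strip at most once, so $\rho\le\|y\|/2$.

\begin{lemma}\label{lem:transport}
If $G$ is strongly connected and $\sum\beta_s=\sum\beta'_s=0$, then
$K(\beta')\ge e^{-\rho\|\beta-\beta'\|}K(\beta)$.
\end{lemma}

\begin{proof}
Superposing shortest paths gives $f\ge0$ with $\partial f=\beta'-\beta$ and $\sum w_af_a\le\rho\|\beta-\beta'\|$. Apply the translation $\ell\mapsto\ell+f$.
\end{proof}

A \emph{level} is a zero, or a component of the union of the corners and the horizontal edges. Assume that every level emits a separatrix. This is automatic if some diagram is strongly connected and has an arrow. Define the \emph{vertical type} $\tau^0$ by contracting the horizontal edges and replacing each other $v_e$ by $iy_e$. A level that emits $q$ separatrices becomes a vertex of angle $q\pi$, possibly an interior marked point.

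The rules for assembling strips, and the constraints on $h$, are the same for $\tau$ and $\tau^0$. For $\tau^0$ we have $\beta=0$. So a pattern occurs for $\tau^0$ exactly when it carries a positive circulation, that is, when it is strongly connected. In that case it also occurs for $\tau$. Let $Z^{\mathrm{sc}}(\tau)$ be the mass of the regular surfaces with strongly connected diagram. Since $\tau^0$ is generic, Lemma~\ref{lem:transport} gives
\begin{equation}\label{equ:compare}
e^{-\|x\|\|y\|}Z(\tau^0)\le Z^{\mathrm{sc}}(\tau)\le e^{\|x\|\|y\|}Z(\tau^0).
\end{equation}
When $\tau$ has no horizontal edge, we have more precisely
\begin{equation}\label{equ:density}
Z^{\mathrm{sc}}(\tau)=\int\frac{K(\beta)}{K(0)}\,dZ_{\tau^0},\qquad
\Bigl|\log\frac{K(\beta)}{K(0)}\Bigr|\le\rho\|x\| .
\end{equation}

\section{Volumes of spaces of bordered surfaces}

This section proves the following theorem.

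\begin{theorem}\label{thm:volume}
Fix $k$ and $L$. The following hold uniformly over generic types $\tau$ with at most $k$ edges and perimeter at most $L$.
\begin{enumerate}
\item If $\tau$ has at most one peak, then $Z(\tau)=O(\Gamma(d))$.
\item If $\tau$ has no peak and all excesses are positive, then $Z(\tau)=(2+o(1))\Gamma(d)$ as $d\to\infty$.
\end{enumerate}
\end{theorem}

\subsection{Parallel boundary}
The next estimate is uniform in the number and the lengths of the edges. This will be important in Section~\ref{subsec:tight}.

\begin{proposition}\label{prop:parallel}
Let $\tau$ have parallel edges and at most $b$ boundary components. Then $Z(\tau)=O_b(\Gamma(d))$. If no component is flat, then $Z(\tau)=(2+O_b(d^{-1/2}))\Gamma(d)$.
\end{proposition}

\begin{proof}
Rotate so that the edges are horizontal. All angles are positive multiples of $\pi$, so \eqref{equ:convex} holds, and there are $2(d-1)$ separatrices. Call $Y$ \emph{minimal} if it has no horizontal saddle connection. Let $Z^{\min}(\tau)$ be the mass of the minimal surfaces.

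\emph{Step 1: minimal surfaces.} A minimal surface with a flat component is a cylinder, and then $Z^{\min}(\tau)=1$. Suppose that no component is flat. Let $\tau_\epsilon$ be $\tau$ with an additional boundary component, a vertical slit of length $\epsilon$ with regular endpoints. A surface of this type is a pair $(Y,p)$, where $p$ is the lower endpoint of the slit. The type $\tau_\epsilon^0$ describes a closed surface with such a slit. This surface lies in a stratum $\kappa$, possibly with marked points, of dimension $d$ and genus at least $(d-b)/4$. Thus $Z(\tau_\epsilon^0)=dZ(\kappa)$, and \eqref{equ:compare} gives $Z^{\mathrm{sc}}(\tau_\epsilon)\to dZ(\kappa)$ as $\epsilon\to0$ along a sequence.

Consider almost any $(Y,p)$. If $Y$ is not minimal, then a short slit misses a horizontal saddle connection, so the slit surface is not regular. If $Y$ is minimal, then the slit surface is regular and all its separatrices become arbitrarily long as $\epsilon\to0$. Once they are longer than $\|x\|$, the diagram is strongly connected. Indeed, by \eqref{equ:constraints}, the arrows entering a set with no leaving arrow have total length at most $\|x\|$.

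Vertical stretching shows that $\int_{\min}\area\,dZ_\tau=dZ^{\min}(\tau)$. Fatou's lemma now gives $Z^{\min}(\tau)\le Z(\kappa)$. Dominated convergence gives equality as soon as $Z(\tau)$ is known to be finite. By \eqref{equ:Aggarwal}, we have $Z^{\min}(\tau)=O(\Gamma(d))$ in all cases.

\emph{Step 2: the other surfaces.} Almost everywhere, each horizontal saddle connection separates. Together they cut $Y$ into a tree of minimal pieces. If $Y$ is not minimal, this tree has at least two leaves. So some saddle connection $\eta$ cuts off a minimal piece $Y_1$ of dimension $u\le d/2$. The other piece $Y_2$ has dimension $d-u$. It has at most $b$ boundary components, because $Y_1$ must have an edge other than $\eta$.

Fix $u$ and the zeros and boundary components that go to $Y_1$. There are then $O(d)$ choices for the first end of $\eta$, and \eqref{equ:dim} determines the second end. By \eqref{equ:convex}, there are at most $N_u$ choices for the zeros. If $u=1$, then $Y_1$ is a cylinder containing a flat component of $\tau$. In this case $Y_2$ has fewer flat components than $Y$, unless $\eta$ uses the only two separatrices of a boundary component. That exception allows $O_b(1)$ choices.

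Let $A_f(N)$ be the supremum of $Z(\tau)/\Gamma(d)$ over our types with $d\le N$ and at most $f$ flat components, and put $A_{-1}=0$. For such a type, \eqref{equ:cutting}, \eqref{equ:sum} and Step~1 give
\[
Z(\tau)/\Gamma(d)\le C+CA_{f-1}(d-1)+Cd^{-1/2}A_b(d-1),\qquad C=C(b).
\]
So every $A_f(N)$ is finite. Iterating in $f$, we obtain for all $N\ge d_0$
\[
A_b(N)\le C'\bigl(1+A_b(d_0)+d_0^{-1/2}A_b(N)\bigr),\qquad C'=C'(b).
\]
Taking $d_0$ large bounds $A_b(N)$ uniformly in $N$. If no component is flat, then $u=1$ does not occur, so $Z(\tau)=Z(\kappa)+O_b(d^{-1/2}\Gamma(d))$.
\end{proof}

\subsection{A bound with polynomial loss}

\begin{lemma}\label{lem:crude}
Let $\tau$ be any type with at most $k$ edges. Suppose that its non-horizontal edges have total length at most $L$ and its horizontal edges have total length at most $T$, where $T\ge1$. Then $Z(\tau)\le C\bigl(T(d+1)\bigr)^Cd!$ with $C=C(k,L)$.
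\end{lemma}

\begin{proof}
Subdivide every edge into three, which does not change $Z(\tau)$, and let $k$ be the new number of edges. Attach a parallelogram to each edge $e$ and glue together its two sides adjacent to $e$. This turns $e$ into a loop bounding a cylinder. The corners of each boundary component merge into one zero. The resulting type $\hat\tau(v)$ has dimension $d+k$ and has $k$ flat components, with holonomies $v=(v_e)$. The cylinders can be recovered from the new surface, so $Z(\tau)\le Z(\hat\tau(v))$.

For a flat boundary, every diagram is strongly connected. Indeed, moving upward around a boundary circle gives a directed cycle through all the arrows that end on it. Let $B$ be the ball of radius $1/T$ about $v$ in $\{\sum v'_e=0\}$. In generic axes, apply Lemma~\ref{lem:transport} to change $x$ into $x'$. Then apply it to the vertical strips to change $y$ into $y'$. This gives $Z(\hat\tau(v))\le CZ(\hat\tau(v'))$ for almost every $v'\in B$.

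For almost every such $v'$ there is a flat disk with edge vectors $-v'_e$ and area at most $C$. To build it, split the edges into those that were horizontal in $\tau$ and the others. Close each family with one more vector and arrange it into a convex polygon. The first polygon has width $O(T)$ and height $O(1/T)$, and the second has bounded perimeter. Glue the two along the additional sides. If one family is empty, a single polygon suffices.

Join each side of this disk to the corresponding boundary circle of a surface of type $\hat\tau(v')$ by a cylinder of area at least $1$. Each such cylinder contributes mass $e^{-1}$. We obtain a closed surface $X$ with $k$ marked points and $k$ distinguished cylinders of circumference $O(T)$. Its stratum $\kappa$ has dimension $d+3k-1$ and does not depend on $v'$.

We count these cylinders by a standard separation argument; compare~\cite{Vor}. If two distinct maximal cylinders of area at least $1$ overlap, then the cross product of their holonomies is at least $1$ in absolute value. Their directions thus differ by at least $1/(CT^2)$. So $X$ contains at most $CT^2\area(X)$ such cylinders. By \eqref{equ:cutting} and \eqref{equ:Aggarwal},
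\[
\int_BZ(\hat\tau(v'))\,dv'\le C\int(T^2\area)^k\,dZ_\kappa\le CT^{2k}(d+4k)!\,.
\]
Since $B$ has volume of order $T^{2-2k}$, the lemma follows.
\end{proof}

\subsection{Small cuts}
For the rest of this section, $\tau$ is generic, with at most $k$ edges and perimeter at most $L$. Constants may depend on $k$ and $L$. By Lemma~\ref{lem:crude} we may assume that $d$ is large.

A strip has two leaving and two entering arrows, except that one arrow is missing at each end of each edge. Together with \eqref{equ:constraints}, this shows that for any set $S$ of strips,
\begin{equation}\label{equ:balance}
\bigl|\#\{a\text{ leaving }S\}-\#\{a\text{ entering }S\}\bigr|\le k,\qquad
\Bigl|\sum_{a\text{ leaving }S}\ell_a-\sum_{a\text{ entering }S}\ell_a\Bigr|\le L .
\end{equation}

\begin{lemma}\label{lem:cuts}
For each $j$ there is $u_0=u_0(j,k,L)$ such that the following holds outside a set of mass $O_j(\Gamma(d)/d)$. After deleting any set of at most $j$ arrows of length at most $d^4$, some connected component of the diagram contains all but at most $u_0$ strips.
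\end{lemma}

\begin{proof}
In this proof $C$ depends on $j,k,L$ but not on $u_0$. Cut along the deleted separatrices. We obtain $r\le j+1$ pieces, with dimensions $d_i$ and with $P_i$ prongs at their zeros. The sum $d'=\sum d_i$ lies in $[d-j,d]$. By \eqref{equ:constraints}, each $d_i$ is within $C$ of the number of strips in its piece. By \eqref{equ:dim}, $P_i\le d_i+C$.

There are at most $d^C$ choices for the separatrices, the boundary combinatorics, and the numbers $d_i,P_i$. Multinomial coefficients increase in each entry. So by \eqref{equ:multinomial} there are at most $d^C\binom{d'}{d_1,\ldots,d_r}^{1/2}$ ways to distribute the zeros. By \eqref{equ:sepcut} and Lemma~\ref{lem:crude}, the exceptional surfaces have mass at most
\[
d^C\,d!\,\max\binom{d'}{d_1,\ldots,d_r}^{-1/2},
\]
where the maximum is over dimensions with $\max d_i\le d'-u_0+C$. Since also $\max d_i\ge d'/r$, the multinomial coefficient is at least $\binom{d'}{u_0-C}$ for large $d$. Now choose $u_0$ large.
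\end{proof}

\begin{lemma}\label{lem:exceptional}
Fix $T$, and suppose that $\tau$ has $p\le1$ peaks. The surfaces whose diagram is not strongly connected, or which have a strip with top and bottom of length at most $T$, have mass $O_T(d^{p-1}\Gamma(d))$.
\end{lemma}

\begin{proof}
Delete one such short strip if there is one. List the strongly connected components of the remaining graph so that all arrows between them point forward. An initial segment of the list is entered only from the deleted strip. By \eqref{equ:balance}, at most $k+4$ arrows of $G$ enter or leave it, each of length at most $L+T$. Discard the exceptional set of Lemma~\ref{lem:cuts}. Then each initial segment, or its complement, has at most $u_0$ strips. So one strongly connected component $G_1$ contains all strips outside a nonempty set $S$ with $|S|\le2u_0$. Only boundedly many arrows join $S$ and $G_1$, and they have bounded length.

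Cut along these arrows. The pieces made from $S$ have bounded mass by Lemma~\ref{lem:crude}. The piece made from $G_1$ has a strongly connected diagram, so it contributes $O(\Gamma(d_1))$ by \eqref{equ:compare} and Proposition~\ref{prop:parallel}. The dimension of a type is the cycle rank of any of its diagrams. Hence $d-d_1=E-|S|$, where $E$ is the number of arrows incident to $S$.

It remains to count the combinatorial choices. The separatrices divide a neighborhood of each vertex into sectors. Each strip has exactly one sector on its top and one on its bottom. Group the $2|S|$ sectors of $S$ into \emph{blocks}, meaning maximal runs of consecutive sectors at a vertex. Each of the $E$ separatrices borders exactly one block. For a block of $t$ sectors there are four cases:
\[
\begin{array}{l|c|c}
\text{block}&\text{separatrices}&\text{possible positions}\\ \hline
\text{part of a vertex, not touching }\partial Y&t+1&O(d)\\
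\text{a whole zero }(t\ge4)&t&O(d)\\
\text{part of a corner, touching }\partial Y&t&O(1)\\
\text{a whole corner }(t\ge2\text{ unless it is a peak})&t-1&O(1)
\end{array}
\]
The blocks determine the separatrices that are cut and the zeros inside the small pieces. The remaining combinatorics allows $O(1)$ choices. If $r$ blocks are of the first two kinds, the total contribution is therefore $O(d^{\,r-E+|S|}\Gamma(d))$.

In the four cases, a block contributes $t/2$, $t/2-1$, $t/2$ and $t/2-1$ to the integer $E-|S|-r$. This integer is at least $-p/2$, so it is nonnegative. If $p=0$, it can vanish only when all blocks are whole corners. But then every arrow incident to $S$ has both ends in $S$, which contradicts the connectedness of $G$. Hence $E-|S|-r\ge1-p$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:volume}}
Part~(1) follows from Lemma~\ref{lem:exceptional}, \eqref{equ:compare} and Proposition~\ref{prop:parallel}.

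In part~(2), Lemma~\ref{lem:exceptional} gives $Z(\tau)=Z^{\mathrm{sc}}(\tau)+o(\Gamma(d))$. The type $\tau^0$ has the same excesses as $\tau$, so $Z(\tau^0)=(2+o(1))\Gamma(d)$. Since $\rho\le L$, by \eqref{equ:density} it suffices to prove that $\rho\to0$ in probability under $Z_{\tau^0}/Z(\tau^0)$. We now work with this measure, for which all strips are rectangles.

First, $\max h_s\to0$ in probability. Fix $\delta>0$. By Lemma~\ref{lem:exceptional}, the probability that some strip has length at most $T$ tends to $0$ for each $T$. If a strip has height greater than $\delta$ and length greater than $T$, reduce its height by $\delta/2$ and keep all other coordinates. This preserves Lebesgue measure and lowers the area by at least $\delta T/2$. The new surface has one of at most $k^2$ vertical types, and it has at most $2L/\delta$ strips that could be the reduced one. By Proposition~\ref{prop:parallel}, such a strip therefore exists with probability $O(\delta^{-1}e^{-\delta T/2})$. Let $d\to\infty$ and then $T\to\infty$.

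Next fix $j$, and take $u_0$ from Lemma~\ref{lem:cuts} for $2j+k$ arrows. Horizontal stretching shows that the mean area is $d$. So, with probability tending to $1$, the area is at most $d^2$, all heights are at most $\delta$, and the conclusion of Lemma~\ref{lem:cuts} holds. Take a shortest path of length $\rho$, and let $S_t$ be the set of strips at distance at most $t$ from its start. For
\[
(u_0+1)\delta<t<\rho-(u_0+1)\delta,
\]
both $S_t$ and its complement contain more than $u_0$ strips of the path. By Lemma~\ref{lem:cuts} and \eqref{equ:balance}, either more than $j$ arrows leave $S_t$, or one of them is longer than $d^3$.

An arrow $a$ leaves $S_t$ for a set of $t$ of measure at most $w_a$. We have $\sum w_a\le2\sum h_s\le L$. The sum of $w_a$ over the arrows longer than $d^3$ is at most $\area/d^3\le1/d$. Therefore
\[
\rho\le2(u_0+1)\delta+L/j+1/d .
\]
Choosing $j$ large and then $\delta$ small completes the proof.\qed

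\subsection{One more saddle connection}
We will use two observations about peaks. If a corner of angle greater than $\pi$ is split in two, then neither part is a peak for an open set of rotations. This is because two arcs of total length greater than $\pi$ overlap in $\mathbb R/\pi\mathbb Z$. Also, if a corner that is not a peak is split by a non-horizontal ray, then at most one part is a peak.

Call a saddle connection \emph{tame} if cutting along it leaves at most one peak, after a suitable generic rotation. By these observations, every saddle connection is tame when the surface is closed or all its angles exceed $\pi$.

\begin{lemma}\label{lem:onemore}
Consider a closed stratum, or a type with at most $k$ edges, perimeter at most $L$ and positive excesses. For tame saddle connections of length at most $L$, the following hold.
\begin{enumerate}
\item Given the prongs at both ends, the nonseparating ones have mass $O(\Gamma(d)/d)$ per unit area of holonomy.
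\item The surfaces with a separating one have mass $O(d^{-1/2}\Gamma(d))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~(1) follows from \eqref{equ:cutting} and Theorem~\ref{thm:volume}(1). In part~(2) the surface has boundary. The pieces have dimensions $u\le d/2$ and $d-u$, and both satisfy \eqref{equ:convex}. If $u=1$, the smaller piece is an annulus, and one of its components is an original component with zero excess. So $u\ge2$. The distribution of the edges has $O(1)$ choices and determines the holonomy. There are $O(d)$ choices for the first prong and at most $N_u$ for the zeros of the smaller piece. Then \eqref{equ:dim} determines the second prong. Apply Theorem~\ref{thm:volume}(1) and \eqref{equ:sum}.
\end{proof}

\section{Holonomy vectors and gaps in arbitrary strata}

\begin{proof}[Proof of Theorem~\ref{thm:holonomy}]
Work under $\mathbb P$ on the whole stratum. Fix $R$ and put $\epsilon=R/\sqrt d$. Let $\Xi$ be the set of unoriented saddle connections of length at most $\epsilon$, each marked by $\sqrt d$ times its holonomy. Call a subset good if its members have disjoint interiors and cutting along them leaves a connected surface whose angles all exceed $\pi$. We verify the hypotheses of Lemma~\ref{lem:Poisson}.

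Given holonomies $v_1,\ldots,v_r$ in a half-plane, there are $P^{2r}$ choices of prongs. All but $O(P^{2r-1})$ of them give angles greater than $\pi$, and each such choice determines a type of dimension $d-r$. By \eqref{equ:Aggarwal}, \eqref{equ:cutting} and Theorem~\ref{thm:volume}(2), ordered good $r$-sets have density
\[
(1+o(1))\,P^{2r}\,\frac{\Gamma(d-r)}{\Gamma(d)}=(1+o(1))\,d^r .
\]
This proves (a), with $\lambda$ equal to Lebesgue measure.

For (b), let $Y$ be the complement of a good set. It suffices to show that, uniformly in the type of $Y$, the probability that some $\eta\in\Xi$ spoils goodness tends to $0$. Such an $\eta$ separates $Y$, creates an angle at most $\pi$, or crosses an edge of $Y$.

In the last case, an initial segment of $\eta$ runs in $Y$ from a vertex $z$ to an interior point $q$ of an edge $e$. Follow $e$ from an endpoint to $q$, and then follow this segment back to $z$. The universal cover of $Y$ is $\mathrm{CAT}(0)$. So the geodesic homotopic to this path has length at most $2\epsilon$ and leaves $e$ at an angle in $(0,\pi)$. Its first segment is a saddle connection in $Y$.

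In all cases, $Y$ contains a saddle connection of length at most $2\epsilon$ that separates or creates an angle at most $\pi$. By Lemma~\ref{lem:onemore}(2), a separating one exists with probability $O(d^{-1/2})$. An angle at most $\pi$ leaves only $O(d)$ choices for the pair of prongs. By Lemma~\ref{lem:onemore}(1), the nonseparating ones have expected number $O(\epsilon^2)=O(1/d)$. This proves (b).

Thus $\sqrt d\,\Lambda^+$ converges under $\mathbb P$ to the Poisson process of intensity $1$. By Lemma~\ref{lem:components}, it also does so on non-hyperelliptic components. Since $P/\sqrt{d\cdot\area}\to1$ in probability, rescaling to unit area proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gaps}]
The cases $r=1$ of (a) and $r=0$ of (b) above were both proved by first moments. They give $\mathbb E|\Xi|\to\pi R^2/2$ on the whole stratum. By the Siegel--Veech formula~\cite{Ve98} and $\mathbb E[1/\area]=1/(d-1)$, the mean measure of $P\Lambda^+$ at unit area is $(1+o(1))$ times Lebesgue measure. Counts in bounded continuity sets thus converge both in distribution and in mean, so they are uniformly integrable. They remain so on non-hyperelliptic components.

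Let $\xi$ be the slope point process of~\cite{FS}, that is, the set of slopes of holonomy vectors in $(0,1)\times\mathbb R$. For an interval $I$, let $T_I=\{(x,y):0<x<1,\ y/x\in I\}$, a triangle of area $|I|/2$. The matrix $\operatorname{diag}(1/P,P)$ maps $T_{P^{-2}I}$ to $P^{-1}T_I$. Hence Theorem~\ref{thm:holonomy} shows that $P^2\xi$ converges to the Poisson process of intensity $1/2$. Multiplicities do not matter because the limit is simple. By uniform integrability, the intensities converge too.

For stationary simple processes on $\mathbb R$, convergence in distribution together with convergence of the intensities implies convergence of the gap sequences under the Palm distributions~\cite[Lemma~11]{FS}. By~\cite[Section~4]{FS}, the functions $G_{\mathcal C;\,j_1,\ldots,j_m}$ are the joint distribution functions of the Palm gaps of $\xi$. The gaps of the limit are independent and exponential with rate $1/2$. Their joint distribution function is continuous, so the convergence is uniform.
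\end{proof}

\section{Point process limit of the length spectrum}

From now on all zeros have order at most $M$, and constants may depend on $M$. In particular $Q\asymp d$. We use standard facts about nonpositive curvature~\cite{BH} and the formula
\begin{equation}\label{equ:simplex}
\operatorname{Leb}\Bigl\{v\in\mathbb C^k:\sum|v_i|\le t\Bigr\}=\frac{(2\pi)^kt^{2k}}{(2k)!}.
\end{equation}

\subsection{Short arcs}
An arc in $Y$ with ends on $\partial Y$ is \emph{essential} if it is not homotopic into $\partial Y$ relative to its ends.

\begin{lemma}\label{lem:arcs}
Fix $k,L,R$. Let $\tau$ have at most $k$ edges, perimeter at most $L$, and all angles in $(\pi,2\pi(M+1))$. The surfaces with an essential arc of length at most $R$ have mass $o(\Gamma(d))$, uniformly in $\tau$.
\end{lemma}

\begin{proof}
Take a shortest essential arc between corners. It has length at most $R'=R+L$. It meets no corner except at its ends, since otherwise one of its two parts would be essential. So it is a geodesic chain of saddle connections $\eta_1,\eta_2,\ldots$.

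These do not cross. Otherwise write the arc as $\alpha\beta\gamma$, where $\beta$ is a loop at a crossing point and, say, $|\alpha|\le|\gamma|$. One of $\alpha\gamma$ and $\alpha\beta\alpha^{-1}$ is essential. The first is shorter than our arc. The second is no longer, and it can be shortened at the crossing point.

Let $\eta_j$ be the first saddle connection that ends at a corner or at a zero already visited. Cut along $\eta_1,\ldots,\eta_i$ with $i<j$. The result is connected, has dimension $d-i$, and has positive excesses. All its angles are at least $\pi$, except possibly the two at the start of $\eta_1$, whose sum exceeds $\pi$. So it has no peak after a suitable rotation. For the same reason $\eta_j$ is tame when $i=j-1$. Given the holonomies, there are at most $C((M+1)d)^i$ choices of prongs, where $C=C(k,M)$.

Fix $J$. If $j>J$, take $i=J$. By Theorem~\ref{thm:volume}(2) and \eqref{equ:simplex}, for large $d$ these surfaces have mass at most
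\[
3C\,\frac{\bigl(2\pi(M+1)R'^2\bigr)^J}{(2J)!}\,\Gamma(d).
\]
If $j\le J$, take $i=j-1$. There are $O_J(1)$ choices of prongs for $\eta_j$, so Lemma~\ref{lem:onemore} bounds the mass by $O_J(d^{-1/2}\Gamma(d))$. Let $d\to\infty$ and then $J\to\infty$.
\end{proof}

\subsection{Poisson convergence of cores}
A \emph{cycle} is an embedded closed geodesic made of saddle connections, which we call its edges. A \emph{core} is one of the following:
\begin{itemize}
\item a cycle whose angles on both sides all exceed $\pi$;
\item a closed cylinder bounded by two single loops at distinct zeros.
\end{itemize}
We regard a cylinder as having one edge. By the flat strip theorem, a core is the union of all the geodesics in one primitive free homotopy class. The \emph{mark} of a core with $k$ edges is its sequence of holonomies, multiplied by $\sqrt{2\pi Q/d}$ and taken modulo cyclic shifts and reversal of orientation. Let $\lambda_k$ be the image in this quotient of the measure $\frac1{2k}(2\pi)^{-k}\operatorname{Leb}$ on $\mathbb C^k$.

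\begin{proposition}\label{prop:cores}
Fix $k_0,L,R$. Under $\mathbb P$, the marks of the cores with at most $k_0$ edges converge to the Poisson process with intensity $\sum_{k\le k_0}\lambda_k$. With probability tending to $1$, each such core of length at most $L$ has a connected complement with no essential arc of length at most $R$.
\end{proposition}

\begin{proof}
Let $\Xi$ be the set of these cores whose marks have total length at most a fixed constant. Call a subset good if its members are disjoint and their complement $Y$ is connected. All angles of $Y$ exceed $\pi$, and its dimension is $d$ minus the number of zeros on the cores. By \eqref{equ:cutting} and Theorem~\ref{thm:volume}(2), each choice of distinct zeros and of prongs contributes a factor $(1+o(1))/d$ per zero to the density of the holonomies.

Consider a rooted oriented core with $k\ge2$ edges and generic holonomies. At a zero of order $m$ there are $m+1$ incoming prongs. For each of them, exactly one of the $m+1$ outgoing prongs makes an angle less than $\pi$. Summing over the zeros gives the density $(Q/d)^k$.

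For $k=1$, a zero carries $(m+1)^2$ choices of a loop, of which $2(m+1)$ have an angle $\pi$. The other loops give the density $(Q-P)/d$. A cylinder has mass $1$ and requires a prong at each of two zeros, which gives $P^2/d^2$. Since $P=d-1$, the total is again $Q/d+o(1)$.

Requiring all zeros to be distinct changes products of these densities by $O(1/d)$. Each core has $2k$ rooted oriented versions. After rescaling, this proves hypothesis (a) of Lemma~\ref{lem:Poisson}.

For (b), suppose that another core spoils a good set. If it meets one of the given cores, then it contains a geodesic arc of bounded length that leaves $\partial Y$ and returns to it. Such an arc is essential, because $\partial Y$ is geodesic. By Lemma~\ref{lem:arcs}, this has conditional probability $o(1)$.

Otherwise a cycle with $k\le k_0$ edges in the interior separates $Y$, where $Y=X$ for the empty set. There are $O(d^k)$ choices of prongs and $k-1$ free holonomies. The dimensions of the two pieces add up to $d-k+1$. Both are at least $2$ by \eqref{equ:convex}, since $Y$ has no component of zero excess. By Theorem~\ref{thm:volume}(1) and \eqref{equ:sum}, the mass is
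\begin{equation}\label{equ:sepcycle}
O\bigl(d^k\,d^{-3/2}\,\Gamma(d-k+1)\bigr)=O\bigl(d^{-1/2}\Gamma(d)\bigr),
\end{equation}
where $d$ denotes the dimension for $Y$. This proves (b). The last assertion follows from \eqref{equ:sepcycle}, the case $r=1$ of (a), and Lemma~\ref{lem:arcs}.
\end{proof}

\subsection{Locally shortest geodesics}\label{subsec:tight}
It remains to show that cores with boundedly many edges account for all short geodesics. The \emph{weight} of a closed curve $\gamma$ is its length $|\gamma|$ if it is null-homologous, and $2|\gamma|$ otherwise. Order curves by weight, breaking ties by length. A closed geodesic through a zero is \emph{tight} if it meets no homotopically nontrivial closed curve that precedes it.

\begin{lemma}\label{lem:tight}
On almost every surface, a tight geodesic $\gamma$ is a cycle, and each component of its complement has a strongly connected diagram.
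\end{lemma}

\begin{proof}
If $\gamma$ passes twice through a point, it splits into two geodesic loops. The shorter one is nontrivial and has length at most $|\gamma|/2$, so it precedes $\gamma$. Hence $\gamma$ is a cycle.

Let $Y$ be a complementary component. Its perimeter equals the weight of $\gamma$. It is almost surely regular, and it has no peak. Suppose that its diagram is not strongly connected. Let $U$ be the piece formed by a strongly connected component with no leaving arrow. All horizontal sides of $U$ are bottom sides. Since $dx$ is closed, their total length is
\[
\Bigl|\int_{\partial Y\cap U}dx\Bigr|=\Bigl|\int_{\partial Y\setminus U}dx\Bigr|<|\partial Y\setminus U| .
\]
So $|\partial U|<|\partial Y|$. Every component of $\partial U$ meets $\gamma$, because separatrices end on $\partial Y$.

Take a horizontal side of $U$. Let $c$ be its component in $\partial U$, and let $U'$ be the adjacent connected piece of $Y\setminus U$. Every strip has a leaving and an entering arrow. No arrow leaves $U$ and none enters $U'$, so both contain directed cycles. Both therefore contain closed curves of nonzero holonomy. Push $c$ slightly into $U$ to make it simple. It cannot bound a disk, since that disk would contain one of these two curves, up to homotopy. Thus $c$ is nontrivial.

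If $c$ is null-homologous, its weight is at most $|\partial U|$. Otherwise $\partial U$ has at least two homologically nontrivial components, and the shorter of two such components has weight at most $|\partial U|$. Both cases contradict tightness.
\end{proof}

\begin{lemma}\label{lem:tail}
Fix $L$ and $\delta>0$. There is $k_0$ such that, for large $g$ and with probability at least $1-\delta$, every tight geodesic of length at most $L$ lies in a core with at most $k_0$ edges.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tight}, we may count tight geodesics using $Z^{\mathrm{sc}}$ in \eqref{equ:cutting}. Each piece has at most two boundary components and perimeter at most $2L$. By \eqref{equ:compare} and Proposition~\ref{prop:parallel}, a piece of dimension $d'$ contributes $O_L(\Gamma(d'))$, regardless of its number of edges.

A cycle has $k\le n\le d/2$ edges and at most $((M+1)d)^k$ choices of prongs. Also $\Gamma(d-k)\le(2/d)^k\Gamma(d)$. By \eqref{equ:simplex}, the nonseparating tight cycles with $k$ edges have expected number at most $C^k/(2k)!$, where $C=C(L,M)$. As in \eqref{equ:sepcycle}, the separating ones have expected number at most $C^kd^{-1/2}/(2k-2)!$. Both bounds are summable in $k$. So we may assume that every tight geodesic is nonseparating and has at most $k_0$ edges.

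The edges of a nonseparating cycle are almost surely pairwise non-parallel. Such a cycle is therefore a core unless it is a single loop $\gamma$ with an angle $\pi$. Then $\gamma$ bounds a maximal cylinder. A saddle connection $\eta$ on the other boundary of this cylinder is parallel to $\gamma$. So almost surely $\gamma\cup\eta$ separates, which forces $|\eta|=|\gamma|$. The other boundary is thus a single loop.

If both loops are at the same zero, there are $O(d)$ choices of prongs, and the complement of the cylinder is a connected surface with parallel edges and dimension $d-2$. By Proposition~\ref{prop:parallel}, such cylinders have expected number $O(1/d)$. In the remaining case the cylinder is a core.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:spectrum}}
Fix $L$ and $\delta>0$. By Lemma~\ref{lem:tail} and Proposition~\ref{prop:cores}, there is $k_0$ such that the following holds with probability at least $1-\delta-o(1)$. Every tight geodesic of length at most $2L$ lies in a core with at most $k_0$ edges whose complement is connected and has no essential arc of length at most $6L$. Call such cores \emph{isolated}.

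We claim that, on this event, every nontrivial class whose geodesics have weight at most $2L$ is a power of an isolated core. There are finitely many such classes, and we argue by induction along our order. Represent the class by a geodesic $\gamma$ through a zero. If $\gamma$ is tight, we are done. Otherwise it meets a nontrivial curve $c$ that precedes it. By induction, $c$ is homotopic to a power of an isolated core $K$.

The curve $c$ passes within distance $L$ of $K$. To see this, pass to the annular cover of $K$, in which the $t$-neighborhood of $K$ is convex. Each side of $K$ has excess at least $2\pi$, so each boundary curve of this neighborhood has length at least $2\pi t$. Nearest-point projection does not increase length. Hence a nontrivial closed curve outside the neighborhood has length at least $2\pi t$, whereas $|c|\le2L$.

It follows that $\gamma$ is freely homotopic to a loop of length at most $6L$ based on $K$. Every excursion of this loop into the complement of $K$ is inessential. So $\gamma$ is homotopic into $K$, which proves the claim.

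On this event, the primitive classes of length at most $L$ therefore correspond bijectively to the cores of length at most $L$ with at most $k_0$ edges. By Proposition~\ref{prop:cores} and \eqref{equ:simplex}, the lengths of these cores, multiplied by $\sqrt{2\pi Q/d}$, converge to the Poisson process with density
\[
\sum_{k\le k_0}\frac{d}{dt}\,\frac{t^{2k}}{2k\,(2k)!}=\sum_{k\le k_0}\frac{t^{2k-1}}{(2k)!}.
\]
Strata with bounded orders have no hyperelliptic component for large $g$. So by Lemma~\ref{lem:components} the same holds on every component, where the exceptional probability is at most $3\delta+o(1)$. As $\delta\to0$ and $k_0\to\infty$, the density tends to $(\cosh t-1)/t$. Finally, the rescaled surface has area $2\pi Q\cdot\area/d$, and $\area/d\to1$ in probability. This proves the theorem.\qed

\begin{thebibliography}{CMSZ}

\bibitem[Agg]{Agg} A.~Aggarwal, \emph{Large genus asymptotics for volumes of strata of Abelian differentials}, with an appendix by A.~Zorich, J. Amer. Math. Soc. \textbf{33} (2020).

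\bibitem[AC]{AC} J.~S. Athreya and J.~Chaika, \emph{The distribution of gaps for saddle connection directions}, Geom. Funct. Anal. \textbf{22} (2012).

\bibitem[AEZ]{AEZ} J.~S. Athreya, A.~Eskin, and A.~Zorich, \emph{Right-angled billiards and volumes of moduli spaces of quadratic differentials on $\mathbb{CP}^1$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

\bibitem[BGL]{BGL} S.~Barazer, A.~Giacchetto, and M.~Liu, \emph{Length spectrum of large genus random metric maps}, Forum Math. Sigma \textbf{13} (2025).

\bibitem[Bol]{Bol} B.~Bollob\'as, \emph{Random graphs}, 2nd ed., Cambridge University Press, 2001.

\bibitem[BRV]{BRV} L.~Bowen, K.~Rafi, and H.~Vallejos, \emph{Benjamini--Schramm limits of high genus translation surfaces: research announcement}, arXiv:2501.03474.

\bibitem[BH]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

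\bibitem[CMSZ]{CMSZ} D.~Chen, M.~M\"oller, A.~Sauvaget, and D.~Zagier, \emph{Masur--Veech volumes and intersection theory on moduli spaces of Abelian differentials}, Invent. Math. \textbf{222} (2020).

\bibitem[Doz]{Doz} B.~Dozier, \emph{Measure bound for translation surfaces with short saddle connections}, arXiv:2002.10026.

\bibitem[EMZ]{EMZ} A.~Eskin, H.~Masur, and A.~Zorich, \emph{Moduli spaces of Abelian differentials: the principal boundary, counting problems, and the Siegel--Veech constants}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{97} (2003).

\bibitem[FS]{FS} K.~Fu and A.~Sanchez, \emph{Point processes and gap statistics for translation surfaces}, arXiv:2610.17277.

\bibitem[JL]{JL} S.~Janson and B.~Louf, \emph{Unicellular maps vs.\ hyperbolic surfaces in large genus: simple closed curves}, Ann. Probab. \textbf{51} (2023).

\bibitem[KZ]{KZ} M.~Kontsevich and A.~Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. \textbf{153} (2003).

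\bibitem[MRR]{MRR} H.~Masur, K.~Rafi, and A.~Randecker, \emph{Lengths of saddle connections on random translation surfaces of large genus}, Comment. Math. Helv. (2026), arXiv:2412.08727.

\bibitem[MS]{MS} H.~Masur and J.~Smillie, \emph{Hausdorff dimension of sets of nonergodic measured foliations}, Ann. of Math. \textbf{134} (1991).

\bibitem[MW]{MW} Y.~Minsky and B.~Weiss, \emph{Cohomology classes represented by measured foliations, and Mahler's question for interval exchanges}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014).

\bibitem[MP]{MP} M.~Mirzakhani and B.~Petri, \emph{Lengths of closed geodesics on random surfaces of large genus}, Comment. Math. Helv. \textbf{94} (2019).

\bibitem[Ran]{Ran} A.~Randecker, \emph{Large-genus asymptotics of saddle connection Siegel--Veech constants}, arXiv:2505.23711.

\bibitem[Ve82]{Ve82} W.~A. Veech, \emph{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. \textbf{115} (1982).

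\bibitem[Ve98]{Ve98} W.~A. Veech, \emph{Siegel measures}, Ann. of Math. \textbf{148} (1998).

\bibitem[Vor]{Vor} Y.~Vorobets, \emph{Periodic geodesics on generic translation surfaces}, Contemp. Math. \textbf{385} (2005).

\bibitem[Yak]{Yak} I.~Yakovlev, \emph{Contribution of $n$-cylinder square-tiled surfaces to Masur--Veech volume of $\mathcal H(2g-2)$}, arXiv:2209.12348.

\bibitem[Zha]{Zha} S.~Zhang, \emph{Distribution of lengths of closed saddle connections on moduli space of large genus translation surfaces}, arXiv:2511.12595.

\end{thebibliography}

\end{document}
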